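\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[title,titletoc]{appendix}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\setlist[enumerate,1]{label=(\alph*)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\pa}{\partial}
\newcommand{\Bbar}{\overline{B}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{One point source determines a generic anisotropic acoustic medium}
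\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An anisotropic acoustic medium is modeled by a Riemannian metric on $\R^n$, $n\ge2$, which is Euclidean outside a ball. It is probed by one point source, or by one plane wave, and the response is recorded on the boundary of the ball for all time. We prove that this single measurement determines a generic metric up to a diffeomorphism. The competing metric is arbitrary, and both metrics may have caustics and trapped geodesics. In even dimensions we also prove, with no genericity assumption, that one plane wave determines every non-constant sound speed lying on one side of the background speed.
\end{abstract}

\noindent\textbf{Keywords:} Inverse scattering; Single measurement; Wave equation; Riemannian metric; Resonances.

\tableofcontents

\section{Introduction}

How many experiments are needed to determine an acoustic medium from the outside? When every boundary source is available, the boundary control method recovers an arbitrary Riemannian metric \cite{BK92,Ta95,KKL}. Much less is known when there are only finitely many sources and they lie outside the inhomogeneity.

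The Carleman method of Bukhgeim and Klibanov \cite{BK81} needs a wave that is initially non-zero throughout the medium. Rakesh and Salo \cite{RS20} adapted it to plane waves and recovered a potential from two of them. One plane wave determines a nearly constant sound speed \cite{MPS23}. For metrics, Oksanen, Rakesh and Salo \cite{ORSa} showed that finitely many plane waves distinguish the Euclidean metric from all others, and Chatterjee, Rakesh and Tushir \cite{CRT} proved the same for point sources. Two non-Euclidean media are compared in \cite{ORSc}, using finitely many plane waves and additional complementary solutions, under convexity, no-caustics and spanning conditions. They are also compared in \cite{ORSd}, where one of the two is close to flat.

Single measurement results for metrics are known in other settings. The source in \cite{HLO} is specially designed and contains infinitely many point sources. On bounded domains and closed manifolds one can expand in eigenfunctions and use simplicity of the spectrum; see \cite{Pi79} and, for passive measurements, \cite{FK25}. No such expansion is available in free space.

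Let $B$ be the open unit ball in $\R^n$, $n\ge2$. A smooth Riemannian metric $g$ on $\R^n$ is \emph{admissible} if $g=g_{Eucl}$ outside $B$. The set $\Gc$ of admissible metrics, with the $C^\infty$ topology, is a Baire space. A smooth positive function $\rho$ is \emph{admissible} if $\rho=1$ outside $B$. Let $\mathcal L$ be $\pa_t^2-\Delta_g$ or $\pa_t^2-\rho\Delta$. A \emph{source} is either a point $p\notin\Bbar$ or a unit vector $\omega$, and it generates the solution $U$ of
\begin{align}
\mathcal LU&=H(t)\,\delta(x-p), & U&=0\ \text{ for } t<0, \label{eq:point}\\
\text{or}\qquad \mathcal LU&=0, & U&=H(t-x\cdot\omega)\ \text{ for } t<-1. \label{eq:plane}
\end{align}
Here $H$ is the Heaviside function. The source is fixed throughout, and we write $U_g$ or $U_\rho$ for the solution. We study two problems posed in \cite{CRT}, with an infinite observation time.
\begin{enumerate}
\item \textbf{The $g$ problem:} Do the traces on $\pa B\times\R$ of finitely many waves $U_g$ determine $g$, up to a diffeomorphism that is the identity outside $B$?
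\item \textbf{The $\rho$ problem:} Does the trace of one wave $U_\rho$ determine $\rho$?
\end{enumerate}
One trace is a function of $n$ variables, while a metric modulo diffeomorphisms consists of $n(n-1)/2$ such functions. For this reason one source is not expected to suffice for the $g$ problem when $n\ge3$; see \cite[Section 1]{CRT}. Our main result is that generically it does.

\begin{theorem}[The $g$ problem]\label{thm:g}
Let $n\ge2$ and fix one source. There is a residual, hence dense, set $\Gc_*\subset\Gc$ with the following property. If $g\in\Gc_*$, $g'$ is any admissible metric, and
\[
U_g=U_{g'}\qquad\text{on }\pa B\times\R,
\]
then $g=\Psi^*g'$ for a diffeomorphism $\Psi$ of $\R^n$ with $\Psi=\mathrm{id}$ outside $B$.
\end{theorem}

For the $\rho$ problem in even dimensions, genericity can be replaced by a sign condition on one of the two media.

\begin{theorem}[The $\rho$ problem in even dimensions]\label{thm:rho}
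Let $n$ be even. Suppose $\rho\not\equiv1$ is admissible and either $\rho\le1$ everywhere or $\rho\ge1$ everywhere. Let the source be any direction $\omega$, or any point $p$ outside a set of measure zero that depends only on $\rho$. If $\rho'$ is admissible and
\[
U_\rho=U_{\rho'}\qquad\text{on }\pa B\times\R,
\]
then $\rho'=\rho$.
\end{theorem}

No sign is imposed on $\rho'-1$ or on $\rho-\rho'$. We make three comments on the scope of the theorems.
\begin{itemize}
\item For $n\ge3$, Theorem \ref{thm:g} is false with $\Gc_*=\Gc$. In polar coordinates about $p$, take an admissible metric $g=ds^2+s^2h_s$, where each $h_s$ has the volume form of the round sphere. Then $\Delta_g=\Delta$ on functions of $s$, so $g$ has the Euclidean data. If $g=\Psi^*g_{Eucl}$ with $\Psi=\mathrm{id}$ outside $B$, then $\Psi$ fixes each ray from $p$ pointwise, so $g=g_{Eucl}$. Every non-trivial choice of $h_s$ is therefore a counterexample.
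\item The proofs also work when $U$ is recorded on $O\times\R$, for any non-empty open set $O\subset\R^n\setminus\Bbar$. In Theorem \ref{thm:g} the competitor may have any topology: $\Bbar$ may be replaced by a compact connected manifold with boundary $\pa B$.
\item Both proofs use analytic continuation in the frequency. They give nothing for a finite observation time, and no stability estimate. The non-self-adjoint $A$ problem of \cite{CRT} is not treated.
\end{itemize}

The proof of Theorem \ref{thm:g} rests on showing that, for generic $g$, the Laplace transforms of the single wave span a dense subspace of $H^2(B)$. It has three parts.
\begin{itemize}
\item Density implies uniqueness, because inner products in $B$ can be computed from the data. The formula we use is a frequency domain form of Blagoveshchenskii's identity \cite{KKL}. It is known in model reduction as the Loewner formula; see \cite{TLM}.
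\item Density is a $G_\delta$ condition, so it need only be checked on a dense class of metrics. We use metrics with a very weak radial interface on $\pa B$, and prove that their resonant states are complete. The Phragm\'en--Lindel\"of approach to completeness goes back to Keldysh and Agmon \cite{Ag62}, and resonances created by a radial interface were studied in \cite{Zw89}.
\item After a small perturbation, the source excites every resonant state. This is the analogue of the Hautus test of control theory \cite{Ha69}. The perturbation argument is in the spirit of \cite{Uh76,KZ95}.
\end{itemize}
Theorem \ref{thm:rho} uses the logarithm in the even dimensional fundamental solution; compare the identities between sheets in \cite{CH13}. Treating $\log k$ as an independent variable turns one experiment into infinitely many. A low frequency limit then gives one harmonic polynomial of each degree, which turns out to be enough. Low frequency expansions were used for ordered sound speeds in \cite{KU25}.

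Section \ref{sec:forward} describes the forward problem. Section \ref{sec:main} states five propositions, deduces the theorems from them, and then proves them. The appendices contain the proof for the forward problem and two estimates.

\section{The forward problem in the frequency domain}\label{sec:forward}

Both operators have the form $\pa_t^2+\mu^{-1}\Ac$ with $\Ac=-\nabla\cdot\sigma\nabla$. For a metric, $\mu=|g|^{1/2}$ and $\sigma=\mu g^{-1}$. For a sound speed, $\mu=1/\rho$ and $\sigma=I$. In this section $\sigma$ and $\mu$ need only be of class $C^2$.

We write $\la\cdot,\cdot\ra$ for the bilinear pairing of distributions and functions. Let $\Hc^t$ be the space of elements of $H^t(\R^n)$ supported in $\Bbar$. Thus $\Hc^0=L^2(B)$, and $\Hc^{-2}$ is the dual of $H^2(B)$.

The frequency $k$ varies in the sector
\[
\Sc:=\{k\ne0:\ |\arg k|<3\pi/4\}.
\]
Let $R_0(k)$ be convolution with
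\[
\tfrac i4\,(k/2\pi|x|)^{n/2-1}H^{(1)}_{n/2-1}(k|x|).
\]
It is holomorphic on $\Sc$ and equals $(-\Delta-k^2)^{-1}$ for $\im k>0$. For a family of operators $X(k)$, put $X^-(k)f:=\overline{X(\bar k)\bar f}$. Then
\begin{equation}\label{eq:jump}
R_0(k)-R_0^-(k)\quad\text{has the kernel}\quad \tfrac i2(2\pi)^{1-n}k^{n-2}\int_{\mathbb S^{n-1}}e^{ik\vartheta\cdot(x-y)}\,d\vartheta .
\end{equation}
Define
\[
V(k):=(\Ac-k^2\mu)-(-\Delta-k^2),\qquad T(k):=I+V(k)R_0(k),\qquad R(k):=R_0(k)T(k)^{-1}.
\]
The operator $V(k)$ is symmetric, and its coefficients vanish outside $B$. The incident field is $v(k)=R_0(k)\delta_p$ or $v(k)=e^{ik\omega\cdot x}$. The total field is
\[
w(k):=v(k)-R(k)V(k)v(k).
\]
It satisfies $(\Ac-k^2\mu)w=0$ near $\Bbar$. For $\kappa>0$ we write $w_\kappa:=w(i\kappa)|_B$.

\begin{proposition}\label{prop:forward}
Let $t\in\{0,-2\}$.
\begin{enumerate}
\item $T(k)$ is a holomorphic family of Fredholm operators of index zero on $\Hc^t$. It is invertible when $\im k\ge0$, so $T(k)^{-1}$ is meromorphic on $\Sc$. The kernel of $T(k)$ does not depend on $t$.
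\item $R(k)=(\Ac-k^2\mu)^{-1}$ for $\im k>0$. Each $w_\kappa\in H^2(B)$ is real and depends continuously on $(\sigma,\mu)\in C^2$. For $G\in\Hc^{-2}$,
\begin{equation}\label{eq:recip}
\la G,w(k)\ra=\la T(k)^{-1}G,v(k)\ra .
\end{equation}
\item If $G\in\Hc^{-2}$ and $R(k)G=R^-(k)G$ for all $k>0$, then $G=0$.
\item If two admissible media have the same trace of $U$ on $\pa B\times\R$, then their total fields agree outside $B$ for all $k\in\Sc$ with $\im k\ge0$.
\end{enumerate}
\end{proposition}

These facts are standard; see Appendix \ref{app:forward}. We also use unique continuation \cite{Ar57}: a solution of $(\Ac-k^2\mu)u=0$ on a connected open set that vanishes on a non-empty open subset is zero.

\section{Proofs of the theorems}\label{sec:main}

\subsection{The key propositions}

For $2\le r\le\infty$, let $\Gc^r$ be the space of $C^r$ metrics that are Euclidean outside $B$. For $g\in\Gc^2$, put
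\[
\Wc(g):=\text{the closed linear span of }\{w_\kappa:\kappa>0\}\text{ in }H^2(B).
\]

\begin{proposition}\label{prop:dense}
Suppose $g,g'\in\Gc$ and $\Wc(g)=H^2(B)$. If $U_g=U_{g'}$ on $\pa B\times\R$, then $g=\Psi^*g'$ for a diffeomorphism $\Psi$ that is the identity outside $B$.
\end{proposition}

\begin{definition}\label{def:layer}
A metric is \emph{layered of order} $m\ge3$ if it has the form
\[
g=(1+\theta(|x|))\,g_0,\qquad \theta(s)=\epsilon\,\chi(s)\,(1-s)_+^m .
\]
Here $\epsilon>0$, and $g_0\in\Gc$ is Euclidean outside a ball $B_1=\{|x|<r_1\}$ with $r_1<1$. The function $\chi$ is smooth, takes values in $[0,1]$, vanishes near $[0,r_1]$, and equals $1$ near $s=1$. Such a metric lies in $\Gc^{m-1}$ and is smooth in $B$.
\end{definition}

The next proposition is the completeness of the resonant states.

\begin{proposition}\label{prop:complete}
Suppose $g$ is layered and $G\in\Hc^{-2}$ is real. If $T(k)^{-1}G$ has no poles in $\Sc$, then $G=0$.
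\end{proposition}

We call $g$ \emph{visible} if
\[
\la f,v(k)\ra\ne0\qquad\text{whenever } k\in\Sc \text{ and } 0\ne f\in\ker T(k).
\]
For a point source this says that no resonant state $R_0(k)f$ vanishes at $p$.

\begin{proposition}\label{prop:visible}
Suppose $g\in\Gc^2$ is smooth in $B$, and $\Omega$ is a ball with $\overline\Omega\subset B$. There are smooth symmetric matrix fields $h$, supported in $\overline\Omega$ and arbitrarily small in $C^\infty$, for which the metric $(g^{-1}+h)^{-1}$ is visible.
\end{proposition}

The last two propositions concern the $\rho$ problem.

\begin{proposition}\label{prop:low}
Under the hypotheses of Theorem \ref{thm:rho}, put $f=1/\rho-1/\rho'$. For each $N\ge0$ there is a harmonic polynomial $Q_N$, of degree exactly $N$, such that
\begin{equation}\label{eq:orth}
\int f\,Q_N\,h\,dx=0\qquad\text{for every harmonic function $h$ on }\R^n .
\end{equation}
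\end{proposition}

\begin{proposition}\label{prop:poly}
Let $f$ be real, integrable and compactly supported. If for each $N\ge0$ some harmonic polynomial $Q_N$ of degree exactly $N$ satisfies \eqref{eq:orth}, then $f=0$.
\end{proposition}

\subsection{Proof of Theorem \ref{thm:g}}

We first show that $\Wc(g)=H^2(B)$ when $g$ is layered and visible. The $w_\kappa$ are real, so it is enough to consider a real $G\in\Hc^{-2}$ that annihilates all of them. By \eqref{eq:recip} and analytic continuation,
\[
\la T(k)^{-1}G,v(k)\ra=0\qquad\text{on }\Sc .
\]
Suppose $T(k)^{-1}G$ has a pole at $k_0$, with leading Laurent coefficient $f\ne0$. Then $T(k_0)f=0$ and $\la f,v(k_0)\ra=0$, which contradicts visibility. So there are no poles, and $G=0$ by Proposition \ref{prop:complete}.

Now fix $u\in H^2(B)$ and $\eta>0$, and set
\[
\mathcal O^r:=\{g\in\Gc^r:\ \operatorname{dist}(u,\Wc(g))<\eta\}.
\]
This set is open in $\Gc^r$ by Proposition \ref{prop:forward}(b). We claim that $\mathcal O^\infty$ is dense in $\Gc$.

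Take an element of $\Gc$ and a finite $r\ge2$. Dilating its coefficients slightly makes it Euclidean near $\pa B$. Multiply the result by $1+\theta$, with $m=r+1$ and $\epsilon$ small. Then apply Proposition \ref{prop:visible} with $\overline\Omega\subset B_1$. We obtain a layered, visible metric $g$, as close in $C^r$ to the original metric as we wish. By the first paragraph, $g\in\mathcal O^r$. Dilation and mollification show that $\Gc$ is dense in $\Gc^r$, so $g$ is a $C^r$ limit of elements of $\mathcal O^\infty$. This proves the claim.

Let $\Gc_*$ be the intersection of the sets $\mathcal O^\infty$, over $u$ in a countable dense subset of $H^2(B)$ and $\eta=1,\frac12,\frac13,\dots$. It is residual, and $\Wc(g)=H^2(B)$ for every $g\in\Gc_*$. The theorem follows from Proposition \ref{prop:dense}.

\subsection{Proof of Theorem \ref{thm:rho}}

Propositions \ref{prop:low} and \ref{prop:poly} give $1/\rho-1/\rho'=0$.

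\subsection{Proof of Proposition \ref{prop:dense}}

Primes refer to $g'$. By Proposition \ref{prop:forward}(d), $w_\kappa$ and $w'_\kappa$ have the same Cauchy data on $\pa B$. Since $\Delta_gw_\kappa=\kappa^2w_\kappa$ in $B$, Green's formula gives
\[
(\tau^2-\kappa^2)\int_Bw_\kappa w_\tau\,dV_g=\int_{\pa B}(w_\kappa\,\pa_\nu w_\tau-w_\tau\,\pa_\nu w_\kappa)\,dS .
\]
The same identity holds for $g'$. Hence
\begin{equation}\label{eq:gram}
\int_Bw_\kappa w_\tau\,dV_g=\int_Bw'_\kappa w'_\tau\,dV_{g'}
\end{equation}
for $\kappa\ne\tau$, and by continuity for $\kappa=\tau$.

To a finite sum $u=\sum c_jw_{\kappa_j}$ associate $u'=\sum c_jw'_{\kappa_j}$. The two have the same Cauchy data. For $\lambda>0$ we have $(\lambda-\Delta_g)u=\sum c_j(\lambda-\kappa_j^2)w_{\kappa_j}$, and likewise for $u'$. So \eqref{eq:gram} implies
\begin{equation}\label{eq:iso}
\|(\lambda-\Delta_g)u\|_{L^2(B,g)}=\|(\lambda-\Delta_{g'})u'\|_{L^2(B,g')} .
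\end{equation}

Fix $\lambda>0$ and $\varphi\in C^\infty(\pa B)$. Let $z,z'$ solve $(\lambda-\Delta_g)z=0$ and $(\lambda-\Delta_{g'})z'=0$ in $B$, both with boundary value $\varphi$. By hypothesis there are finite sums $u_j\to z$ in $H^2(B)$. Then $u_j'|_{\pa B}\to\varphi$ in $H^{3/2}(\pa B)$, and $(\lambda-\Delta_{g'})u_j'\to0$ in $L^2(B)$ by \eqref{eq:iso}. The elliptic estimate for the Dirichlet problem gives $u_j'\to z'$ in $H^2(B)$. Therefore
\[
\pa_\nu z'=\lim\pa_\nu u_j'=\lim\pa_\nu u_j=\pa_\nu z .
\]
So the Dirichlet-to-Neumann maps of $\lambda-\Delta_g$ and $\lambda-\Delta_{g'}$ agree for all $\lambda>0$.

We now use the following theorem \cite{BK92,Ta95,KKL,KKLM}. If two smooth compact connected Riemannian manifolds with the same boundary have the same Dirichlet-to-Neumann maps for all $\lambda>0$, then there is an isometry between them that fixes the boundary pointwise.

Extend this isometry by the identity outside $B$. The extension is a distance preserving bijection from $(\R^n,g)$ to $(\R^n,g')$, so it is a smooth isometry by the Myers--Steenrod theorem.

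\subsection{Proof of Proposition \ref{prop:complete}}

Put
\[
e(k):=R(k)G-R^-(k)G=R(k)G-\overline{R(\bar k)G}.
\]
By hypothesis $e$ is holomorphic on $\Sc$. It solves $(\Ac-k^2\mu)e=0$ on $\R^n$, so it takes values in $H^2_{loc}$. Fix a real $\psi\in C_c^\infty(B_1)$ and let $F(k):=\la e(k),\psi\ra$. Then $|F(\bar k)|=|F(k)|$.

We need two estimates. The first, proved in Appendix \ref{app:order}, is that for some $N_0$,
\begin{equation}\label{eq:order}
|F(k)|\le\exp(|k|^{N_0})\qquad\text{for }|\arg k|\le\pi/8,\ |k|\text{ large}.
\end{equation}
The second is that for each $\delta\in(0,\pi/8)$ there are $C,c>0$ with
\begin{equation}\label{eq:decay}
|F(k)|\le Ce^{-c|k|}\qquad\text{for }-\pi/2\le\arg k\le-\delta,\ |k|\ge1 .
\end{equation}

\medskip\noindent\underline{The two estimates imply the proposition.}

Take $2\delta<\pi/N_0$. By the Phragm\'en--Lindel\"of principle, $F$ is bounded on $\{|\arg k|\le\delta,\ |k|\ge1\}$. So $F$ is bounded on the half plane $\re k\ge1$, and $|F(1+iy)|\le Ce^{-c|y|}$. A bounded holomorphic function on this half plane that is not identically zero satisfies
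\[
\int_\R\frac{\log|F(1+iy)|}{1+y^2}\,dy>-\infty ;
\]
see \cite[Chapter III]{Ko88}. Hence $F\equiv0$. As $\psi$ was arbitrary, $e(k)=0$ in $B_1$, and then in $\R^n$ by unique continuation. Proposition \ref{prop:forward}(c) gives $G=0$.

\medskip
It remains to prove \eqref{eq:decay}. Put $\kappa=ik$, so that $\Ac-k^2\mu=\Ac+\kappa^2\mu$. We work with large $\kappa$ in the sector
\[
\Sigma:=\{-\pi/8\le\arg\kappa\le\pi/2-\delta/2\},
\]
which corresponds to a part of $\Sc\cap\{\im k<0\}$. The letters $C,c$ denote positive constants that may depend on $g,G,\psi,\delta$. On any domain the form $q(u,z)=\int(\sigma\nabla u\cdot\nabla z+\kappa^2\mu uz)$ is coercive, because
\begin{equation}\label{eq:coercive}
\re\Big(\frac{\bar\kappa}{|\kappa|}\,q(u,\bar u)\Big)=\cos(\arg\kappa)\int\big(\sigma\nabla u\cdot\nabla\bar u+|\kappa|^2\mu|u|^2\big).
\end{equation}
In particular Dirichlet problems are uniquely solvable. Also $R^-(k)=(\Ac+\kappa^2\mu)^{-1}$ is bounded from $L^2$ to $H^2$ uniformly in $\kappa$. By duality,
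\begin{equation}\label{eq:Rminus}
\|R^-(k)G\|_{L^2(\R^n)}\le C .
\end{equation}

\medskip\noindent\underline{We compare $g$ with a radial metric.}

Let $\mathring g=(1+\theta(|x|))g_{Eucl}$, which equals $g$ outside $B_1$. Write $s=|x|$. Let $Y$ be a spherical harmonic of degree $\ell$, and put
\[
\nu=\ell+n/2-1,\qquad \tau=(|\kappa|^2+\ell^2)^{1/2},\qquad \xi=(\kappa^2+\ell^2)^{1/2}.
\]
On $\Sigma$ we have $c\tau\le\re\xi\le|\xi|\le\tau$. Consider three solutions with boundary value $Y$ on $\pa B$. The Euclidean solution in $B$ is $u^0Y$, and the decaying Euclidean solution outside $B$ is $u^+Y$, where
\[
u^0(s)=s^{1-n/2}\frac{I_\nu(\kappa s)}{I_\nu(\kappa)},\qquad u^+(s)=s^{1-n/2}\frac{K_\nu(\kappa s)}{K_\nu(\kappa)} .
\]
The solution in $B$ for the metric $\mathring g$ is denoted by $\mathring u(s)Y$. Define
\[
a=(u^0)'(1),\qquad b=(u^+)'(1),\qquad d=\mathring u'(1)-a .
\]
These are holomorphic in $\kappa$. The following lemma is proved in Appendix \ref{app:radial}.

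\begin{lemma}\label{lem:radial}
As $|\kappa|\to\infty$ in $\Sigma$, uniformly in $\ell$,
\[
a=\xi+o(\tau),\qquad b=-\xi+o(\tau),\qquad
d=\epsilon\,m!\,\frac{(n-1)\kappa^2+(n-2)\ell^2}{(2\xi)^{m+1}}+o(\tau^{1-m}).
\]
Further, for large $|\kappa|$,
\[
\|\mathring uY\|_{H^1(B_1)}\le Ce^{-c\tau}\|Y\|_{L^2(\pa B)},\qquad \int_1^\infty|u^+|^2s^{n-1}ds\ge c/\tau .
\]
\end{lemma}

Let $u_\varphi$ and $\mathring u_\varphi$ be the solutions in $B$, for $g$ and for $\mathring g$, with boundary value $\varphi\in H^{3/2}(\pa B)$. Put $E\varphi:=\pa_s(u_\varphi-\mathring u_\varphi)|_{\pa B}$. Below, $\|\cdot\|$ is the norm of $L^2(\pa B)$.

By the lemma and the orthogonality of spherical harmonics, $\|\mathring u_\varphi\|_{H^1(B_1)}\le Ce^{-c|\kappa|}\|\varphi\|$. The difference $u_\varphi-\mathring u_\varphi\in H^1_0(B)$ satisfies
\[
q_g(u_\varphi-\mathring u_\varphi,z)=(q_{\mathring g}-q_g)(\mathring u_\varphi,z),\qquad z\in H^1_0(B).
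\]
Also $\la E\varphi,\varphi_1\ra=(q_g-q_{\mathring g})(u_\varphi,\mathring u_{\varphi_1})$ for every smooth $\varphi_1$. Both right hand sides are integrals over $B_1$. Hence \eqref{eq:coercive} gives, with a smaller $c$,
\begin{equation}\label{eq:E}
\|u_\varphi\|_{H^1(B_1)}+\|E\varphi\|\le Ce^{-c|\kappa|}\|\varphi\| .
\end{equation}

From now on $\varphi=e(k)|_{\pa B}$, so $e(k)=u_\varphi$ in $B$. By \eqref{eq:E}, the estimate \eqref{eq:decay} will follow once we show that $\|\varphi\|\le|\kappa|^C$ for large $\kappa$ with $0\le\arg\kappa\le\pi/2-\delta$.

\medskip\noindent\underline{We match Cauchy data on $\pa B$.}

A subscript $\ell$ denotes the component of degree $\ell$. Outside $B$, the $\ell$ component of $R^-(k)G$ is $u^+(s)\gamma_\ell$ for a spherical harmonic $\gamma_\ell$. By \eqref{eq:Rminus} and Lemma \ref{lem:radial},
\begin{equation}\label{eq:gamma}
\sum_\ell\|\gamma_\ell\|^2/\tau\le C .
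\end{equation}
The $\ell$ component of $R(k)G=R_0(k)T(k)^{-1}G$ outside $B$ is a multiple of $s^{1-n/2}H^{(1)}_\nu(ks)$. The connection formulas \cite[\S10.27]{DLMF} show that $H^{(1)}_\nu(-i\kappa s)$ is a constant multiple of $K_\nu(\kappa s)+i\pi e^{-i\pi\nu}I_\nu(\kappa s)$. So this component is $(u^++Xu^0)\beta_\ell$ for a spherical harmonic $\beta_\ell$, where
\begin{equation}\label{eq:X}
X=i\pi e^{-i\pi\nu}\frac{I_\nu(\kappa)}{K_\nu(\kappa)}=i\pi e^{-i\pi\nu}I_\nu(\kappa)^2(a-b).
\end{equation}
The second equality is the Wronskian identity $I_\nu K_\nu\,(a-b)=1$.

Since $e\in H^2_{loc}$, its interior and exterior Cauchy data agree:
\[
\varphi_\ell=(1+X)\beta_\ell-\gamma_\ell,\qquad (a+d)\varphi_\ell+(E\varphi)_\ell=(b+Xa)\beta_\ell-b\gamma_\ell .
\]
Eliminating $\beta_\ell$ and writing $A=a-b+d$, we obtain
\begin{equation}\label{eq:mode}
(A+Xd)\,\varphi_\ell=X(a-b)\gamma_\ell-(1+X)(E\varphi)_\ell .
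\end{equation}
By Lemma \ref{lem:radial}, $|A|$ and $|a-b|$ are comparable to $\tau$, and $|d|\le C\tau^{1-m}$.

\medskip\noindent\underline{We bound $\varphi$ on a well chosen circle.}

Fix a large $\kappa_0$ with $0\le\arg\kappa_0\le\pi/2-\delta$. The disc $|\kappa-\kappa_0|\le2$ lies in $\Sigma$.

First let $\ell>20|\kappa_0|$. The bound $|I_\nu(\kappa)|\le e^{|\kappa|}|\kappa/2|^\nu/\Gamma(\nu+1)$ and \eqref{eq:X} give $|X|\le2^{-\ell}$ on this disc. So \eqref{eq:mode} implies
\begin{equation}\label{eq:high}
\|\varphi_\ell\|\le C\big(2^{-\ell}\|\gamma_\ell\|+\|(E\varphi)_\ell\|\big).
\end{equation}

Next let $\ell\le20|\kappa_0|$. On $\Sigma$ we have $|(n-1)\kappa^2+(n-2)\ell^2|\ge c|\kappa|^2$. So $d$ equals its leading term times $1+o(1)$, and $|d|$ is comparable to $|\kappa_0|^{1-m}$. Put
\[
Z:=Xd/A=I_\nu(\kappa)^2\,y(\kappa),\qquad y:=i\pi e^{-i\pi\nu}(a-b)\,d/A .
\]
The function $Z$ is holomorphic and has no zeros in the disc. As $|\kappa_0|\to\infty$, Lemma \ref{lem:radial} gives $y(\kappa)/y(\kappa_0)\to1$, uniformly in the disc and in $\ell$. By Cauchy's estimate, on $|\kappa-\kappa_0|\le1$,
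\[
(\log Z)'=\frac{2(a+n/2-1)}{\kappa}+\frac{y'}{y}=\frac{2\xi(\kappa_0)}{\kappa_0}+o(1).
\]
The constant $2\xi(\kappa_0)/\kappa_0$ has modulus between $c$ and $C$. So $\log Z$ is bi-Lipschitz on this unit disc, with constants independent of $\ell$ and $\kappa_0$.

Let $\eta=|\kappa_0|^{-2}$. The part of the unit disc where $\log Z$ is within $\eta$ of $i\pi+2\pi i\mathbb Z$ is then a union of at most $C$ sets, each of diameter at most $C\eta$. Outside these sets, $|1+Z|\ge c\eta(1+|Z|)$. Taken over all $\ell\le20|\kappa_0|$, their diameters add up to at most $C/|\kappa_0|$. So some circle centered at $\kappa_0$, with radius in $[1/2,1]$, misses all of them. On this circle,
\[
\frac{1+|X|}{|A+Xd|}\le C|\kappa_0|^{m-1}\frac{1+|Z|}{|1+Z|}\le C|\kappa_0|^{m+1}\qquad\text{for all }\ell\le20|\kappa_0| .
\]
Combining this with \eqref{eq:gamma}, \eqref{eq:mode} and \eqref{eq:high} gives
\[
\|\varphi\|\le|\kappa_0|^C\,(1+\|E\varphi\|)
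\]
on the circle. By \eqref{eq:E} the last term can be absorbed, so $\|\varphi\|\le2|\kappa_0|^C$ there. Since $\varphi$ is holomorphic in $\kappa$, the maximum principle gives the same bound at $\kappa_0$. This proves \eqref{eq:decay}.

\subsection{Proof of Proposition \ref{prop:visible}}

Let $h$ range over a small neighborhood of $0$ in the Fr\'echet space of smooth real symmetric matrix fields supported in $\overline\Omega$. Let $T_h(k)$ be the operator for the metric $g_h=(g^{-1}+h)^{-1}$, and define
\[
\Bc(h,k):L^2(B)\to L^2(B)\times\C,\qquad \Bc(h,k)f=\big(T_h(k)f,\ \la f,v(k)\ra\big).
\]
This is a Fredholm operator of index $-1$, smooth in $h$ and holomorphic in $k$. The metric $g_h$ is visible exactly when $\Bc(h,k)$ is injective for all $k\in\Sc$.

For a compact $K\subset\Sc$, the set of $h$ for which $\Bc(h,k)$ is injective for all $k\in K$ is open. By Baire's theorem it suffices to show that this set is dense. Suppose instead that it misses a non-empty open set $\mathcal X$.

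\medskip\noindent\underline{We select a smooth branch of resonances.}

Fix $h_1\in\mathcal X$. The operator $T_{h_1}(k)$ fails to be invertible at finitely many points of $K$. Surround them by small disjoint discs. For $h$ near $h_1$, $T_h(k)$ is invertible on the rest of $K$. In each disc, a Schur complement shows that the non-invertible points are the zeros of a scalar function, smooth in $h$ and holomorphic in $k$. The number of zeros, counted with multiplicity, is constant.

Move to a nearby $h$ at which the number of distinct zeros is maximal. Near that $h$ no zero can split, so the distinct zeros $k_j(h)$ have constant multiplicity. They are therefore smooth functions of $h$, being given by contour integrals.

The finitely many closed sets $\{h:\ker\Bc(h,k_j(h))\ne0\}$ cover an open set, so one of them has an interior point. Write $k(h)$ for the corresponding zero. Pass to an open subset on which $\dim\ker\Bc(h,k(h))$ is minimal. There this dimension is constant and positive, so the kernels form a smooth bundle along every line.

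\medskip\noindent\underline{We differentiate and reach a contradiction.}

Fix $h$ in this open set. Put $k=k(h)$, take $0\ne f\in\ker\Bc(h,k)$, and let $\phi=R_0(k)f$. For any direction $\dot h$, extend $f$ to a smooth section of the kernel bundle along the line through $h$ in that direction. Differentiation gives
\begin{equation}\label{eq:diff}
\Bc\dot f+\dot k\,(\pa_k\Bc)f+(\dot V\phi,0)=0,
\end{equation}
where $\dot V$ is the derivative of $V(k)$ with respect to the metric.

The cokernel of $\Bc$ has dimension at least $2$. So some non-zero $(\psi,c)\in L^2(B)\times\C$ annihilates both the range of $\Bc$ and the vector $(\pa_k\Bc)f$. The first condition says that
\[
\psi=-R_0(k)V(k)\psi-c\,v(k)\qquad\text{in }B .
\]
The right hand side extends $\psi$ to a solution of $(\Ac-k^2\mu)\psi=0$ on $\R^n\setminus\{p\}$, or on $\R^n$ for a plane wave. The function $\phi\ne0$ solves the same equation on $\R^n$. Both are smooth in $\Omega$.

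By \eqref{eq:diff}, $\la\dot V\phi,\psi\ra=0$ for all $\dot h$. The variation of the volume density is $\dot\mu=-\frac12\mu\,(g_h)_{ij}\dot h^{ij}$. So this identity means that, in $\Omega$,
\[
d\phi\otimes d\psi+d\psi\otimes d\phi=\big(g_h^{ij}\,\pa_i\phi\,\pa_j\psi-k^2\phi\psi\big)\,g_h .
\]
If $n=2$, taking the trace gives $\phi\psi=0$. If $n\ge3$, the left side has rank at most $2$, so both sides vanish. The trace of the left side then gives $g_h^{ij}\pa_i\phi\,\pa_j\psi=0$, and again $\phi\psi=0$.

By unique continuation $\phi$ is not identically zero in $\Omega$. So $\psi$ vanishes on an open set, and hence on all of $B$. Then $c\,v(k)=0$ in $B$, so $c=0$. This contradicts $(\psi,c)\ne0$.

\subsection{Proof of Proposition \ref{prop:low}}

Put $q=1/\rho-1$ and $q'=1/\rho'-1$. For small $k>0$, the field $w(k)$ is the unique solution in $L^2(B)$ of $w=v+k^2R_0(k)(qw)$.

Let $Y_{\ell j}$ be a real orthonormal basis of spherical harmonics, with $\ell$ the degree. Put $\nu=\ell+n/2-1$ and
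\[
\psi_{\ell j}(x,k):=|x|^\ell\,Y_{\ell j}(x/|x|)\,\frac{J_\nu(k|x|)}{(k|x|)^{\nu}} .
\]
The last factor is an entire function of $k^2|x|^2$. For real $k$ its modulus is at most $2^{-\nu}/\Gamma(\nu+1)$, which is its value at $0$. The functions $\psi_{\ell j}(\cdot,0)$ form a basis of the harmonic polynomials. We have the classical expansion
\[
e^{ik\omega\cdot x}=\sum_{\ell,j}c_{\ell j}\,\psi_{\ell j}(x,k),\qquad c_{\ell j}=(2\pi)^{n/2}(ik)^\ell\,Y_{\ell j}(\omega).
\]
Since $n$ is even, the series for the Hankel function of integer order \cite[\S10.8]{DLMF} gives
\[
R_0(k)=R_1(k)+(\log k)\,R_2(k),
\]
where $R_1$ and $R_2$ are entire in $k$. Here $R_1$ is a fundamental solution of $-\Delta-k^2$, and $R_2$ has the kernel
\[
-(2\pi)^{-n}k^{n-2}\int_{\mathbb S^{n-1}}e^{ik\vartheta\cdot(x-y)}d\vartheta=-\sum_{\ell,j}k^{n-2+2\ell}\,\psi_{\ell j}(x,k)\,\psi_{\ell j}(y,k).
\]

\medskip\noindent\underline{We replace $\log k$ by an independent variable.}

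For $L\in\C$, let $w(k,L)$ be the solution of
\begin{equation}\label{eq:LS}
w=v(k,L)+k^2(R_1+LR_2)(qw)\qquad\text{in }B,
\end{equation}
whenever this equation is uniquely solvable. Here $v(k,L)=e^{ik\omega\cdot x}$ or $v(k,L)=(R_1+LR_2)\delta_p$. Then $(\Delta+k^2(1+q))w=0$ in $B$, and $w(k,\log k)=w(k)$. Define $w'(k,L)$ in the same way, using $q'$.

By the Neumann series, $k^2w$ and $k^2w'$ are holomorphic $H^2(B)$-valued functions of $(k,k^2L)$ near $(0,0)$. By Proposition \ref{prop:forward}(d), their Cauchy data agree when $L=\log k$ and $k>0$ is small. A convergent series $\sum C_{ij}k^i(k^2\log k)^j$ that vanishes for small $k>0$ has zero coefficients, since otherwise one term would dominate as $k\to0$. So the Cauchy data agree whenever $k$ and $k^2L$ are small.

Let $h$ be harmonic. For small $k>0$, let $z_k$ solve $(\Delta+k^2(1+q'))z_k=0$ in $B$ with $z_k=h$ on $\pa B$. Then $z_k\to h$ in $L^2(B)$ as $k\to0$. Green's formula applied to $w-w'$ and $z_k$ gives
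\begin{equation}\label{eq:green}
\int_Bf\,w(k,L)\,z_k\,dx=0
\end{equation}
for small $L$. For fixed $k$, the function $w(k,L)$ is meromorphic in $L\in\C$ by the analytic Fredholm theorem. So \eqref{eq:green} holds for every $L$ at which \eqref{eq:LS} is uniquely solvable.

\medskip\noindent\underline{We let $k\to0$ while $L\to\infty$.}

Fix an integer $N\ge-1$ and take $L=k^{-n-2N-1}$. Let $D$ be the diagonal operator on $\ell^2$ with entries
\[
D_\ell=Lk^{n+2\ell}=k^{2(\ell-N)-1}.
\]
These tend to infinity for $\ell\le N$, and are at most $k$ for $\ell>N$. Define
\[
P_k:\ell^2\to L^2(B),\quad P_ka=\sum a_{\ell j}\psi_{\ell j}(\cdot,k),\qquad S_k=(I-k^2R_1q)^{-1},\qquad \Gamma_k=P_k^t\,q\,S_kP_k ,
\]
where $P_k^t$ is the transpose. As $k\to0$ we have $P_k\to P_0$, $S_k\to I$ and $\Gamma_k\to\Gamma_0$ in operator norm.

For a plane wave, \eqref{eq:LS} is equivalent to
\begin{equation}\label{eq:sysplane}
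w=S_kP_ka,\qquad a+D\Gamma_ka=c .
\end{equation}
For a point source it is equivalent to
\begin{equation}\label{eq:syspoint}
w=S_k(R_1\delta_p+P_ka),\qquad a+D\Gamma_ka=-D\Big(k^{-2}\big(\psi_{\ell j}(p,k)\big)_{\ell,j}+P_k^t\,q\,S_kR_1\delta_p\Big).
\end{equation}
Divide the rows with $\ell\le N$ by $D_\ell$. The operator acting on $a$ then converges in norm to
\[
a\mapsto\big((\Gamma_0a)_{\ell\le N},\ a_{\ell>N}\big).
\]
The block $\ell,\ell'\le N$ of $\Gamma_0$ has entries $\int q\,\psi_{\ell j}(x,0)\,\psi_{\ell'j'}(x,0)\,dx$. It is definite, because $q$ has one sign and is non-zero on an open set. So the limit operator is invertible, and \eqref{eq:LS} is uniquely solvable for small $k$.

For a plane wave, multiply \eqref{eq:sysplane} by $k^{-N-1}$. In a row with $\ell\le N$, the right hand side is a constant times $k^{N-\ell}$. In a row with $\ell>N$, it is $k^{-N-1}c_{\ell j}$, a constant times $k^{\ell-N-1}$. So the right hand side converges in $\ell^2$. Its limit vanishes for $\ell>N+1$, and its $\ell=N+1$ part is non-zero because $\sum_jY_{\ell j}(\omega)^2>0$. Hence $k^{-N-1}w$ converges in $L^2(B)$ to a harmonic polynomial of degree exactly $N+1$.

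For a point source, take $N\ge0$ and multiply \eqref{eq:syspoint} by $k^2$. The right hand side tends to $-\psi_{\ell j}(p,0)$ for $\ell\le N$, and to $0$ for $\ell>N$. Hence $-k^2w$ converges to the harmonic polynomial $Q$ of degree at most $N$ that satisfies
\[
\int q\,Q\,Q'\,dx=Q'(p)\qquad\text{for all harmonic polynomials $Q'$ of degree at most }N .
\]
Choose, depending only on $q$, a harmonic polynomial $\Pi_N$ of degree exactly $N$ that is orthogonal, for the weight $q$, to all those of lower degree. If $\deg Q<N$, taking $Q'=\Pi_N$ gives $\Pi_N(p)=0$. So $Q$ has degree exactly $N$, for every $N$, provided $p$ lies outside $\bigcup_N\{\Pi_N=0\}$. This is the exceptional set in Theorem \ref{thm:rho}, and it has measure zero.

In both cases, rescaling \eqref{eq:green} and letting $k\to0$ gives \eqref{eq:orth}.

\subsection{Proof of Proposition \ref{prop:poly}}

Taking real or imaginary parts, we may assume that each $Q_N$ is real. Let $\Phi(\zeta)=\int f(x)e^{\zeta\cdot x}dx$, an entire function on $\C^n$. The function $e^{\zeta\cdot x}$ is harmonic when $\zeta$ lies on the cone $\mathcal C=\{\zeta\cdot\zeta=0\}$. So \eqref{eq:orth} implies
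\[
Q_N(\pa_\zeta)\Phi=0\qquad\text{on }\mathcal C,\ \text{for every }N .
\]

Suppose $\Phi\not\equiv0$. Write $\Phi=(\zeta\cdot\zeta)^N\Theta$, with $\Theta$ entire and $N\ge0$ as large as possible. The polynomial $\zeta\cdot\zeta$ has no repeated factor, so $\Theta$ does not vanish identically on $\mathcal C$.

Let $\widetilde Q$ be the homogeneous part of $Q_N$ of degree $N$. When $Q_N(\pa_\zeta)$ is applied to $(\zeta\cdot\zeta)^N\Theta$, a term survives on $\mathcal C$ only if each of the $N$ factors $\zeta\cdot\zeta$ receives one derivative. Hence
\[
0=Q_N(\pa_\zeta)\Phi=2^NN!\,\widetilde Q\,\Theta\qquad\text{on }\mathcal C .
\]
We claim that $\widetilde Q$ is non-zero on a dense subset of $\mathcal C$. For $n\ge3$ the cone is irreducible, and a non-zero harmonic polynomial is not divisible by $\zeta\cdot\zeta$. For $n=2$ the cone consists of two lines. The real polynomial $\widetilde Q$ equals $\alpha(\zeta_1+i\zeta_2)^N+\bar\alpha(\zeta_1-i\zeta_2)^N$ and is not zero, so it vanishes identically on neither line.

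Therefore $\Theta=0$ on $\mathcal C$, a contradiction. So $\Phi\equiv0$ and $f=0$.

\begin{appendices}

\section{Proof of Proposition \ref{prop:forward}}\label{app:forward}

(a) For $\im k>0$, the operator $\Ac-k^2\mu$ is an isomorphism $H^{t+2}(\R^n)\to H^t(\R^n)$. This holds for $t=0,-1$ by elliptic theory, and for $t=-2$ by duality. The inverse is symmetric and depends continuously on the coefficients in $C^2$. Localizing shows that $L^2_{loc}$ solutions of $(\Ac-k^2\mu)\phi=0$ lie in $H^2_{loc}$, for any $k$.

Since $T(k)=(\Ac-k^2\mu)R_0(k)$, we have
\begin{equation}\label{eq:Tinv}
T(k)^{-1}=I-V(k)(\Ac-k^2\mu)^{-1},\qquad \im k>0 ,
\end{equation}
and this operator preserves $\Hc^t$. For any $k,k_0\in\Sc$,
\begin{equation}\label{eq:Tdiff}
T(k)-T(k_0)=V(k)\big(R_0(k)-R_0(k_0)\big)+(k_0^2-k^2)(\mu-1)R_0(k_0).
\end{equation}
This is compact, because $R_0(k)-R_0(k_0)$ gains four derivatives. So $T(k)$ is Fredholm of index zero.

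If $T(k)f=0$, then $\phi=R_0(k)f$ solves the homogeneous equation. Hence $\phi\in H^2_{loc}$ and $f=-V\phi\in\Hc^0$. If also $k>0$, then $\phi$ is outgoing and has zero flux. Rellich's theorem and unique continuation give $\phi=0$, so $f=0$.

(b) The first two claims follow from the above. By \eqref{eq:Tinv} and symmetry, for $\im k>0$,
\[
\la G,w\ra=\la G-VRG,v\ra=\la T^{-1}G,v\ra .
\]
The identity extends to $\Sc$ by analytic continuation.

(c) The operator $P=\mu^{-1}\Ac$ is self-adjoint and non-negative on $L^2(\mu\,dx)$, with trivial kernel. Put $G_1=(\Ac+\mu)^{-1}G\in L^2$. For $\im k>0$,
\[
R(k)G=G_1+(k^2+1)(P-k^2)^{-1}G_1 .
\]
So the hypothesis says that $(P-\lambda)^{-1}G_1$ has no jump across $(0,\infty)$. By Stone's formula $G_1\in\ker P$, so $G=0$.

(d) The solution $U$ is tempered in $t$ and vanishes on $\Bbar$ for $t<-1$. The equation shows that its averages in $t$ are smooth near $\Bbar$, and this defines the trace. Taking the Laplace transform of \eqref{eq:point} or \eqref{eq:plane} gives
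\[
\int e^{-\kappa t}U\,dt=\kappa^{-1}w(i\kappa),\qquad\kappa>0 .
\]
For two media with the same trace, the difference of the total fields lies in $H^2(\R^n)$. It solves $(-\Delta+\kappa^2)u=0$ outside $\Bbar$ and vanishes on $\pa B$. So it vanishes outside $B$, and the claim follows by analytic continuation in $k$. If the data are given on an open subset of $\R^n\setminus\Bbar$ instead, use the real analyticity of $u$ there.

\section{Proof of Lemma \ref{lem:radial}}\label{app:radial}

Normalize $\|Y\|_{L^2(\pa B)}=1$. For $\mathring g$ we have $\sigma=\alpha I$, with
\[
\alpha=(1+\theta)^{n/2-1},\qquad \mu=(1+\theta)^{n/2}.
\]
For a function $W=u(s)Y$ on $B$, the angular part of the gradient gives $\int_B|\nabla W|^2\ge\ell^2\int_B|W|^2$. So \eqref{eq:coercive} controls $\int_B(|\nabla W|^2+\tau^2|W|^2)$.

Let $W$ be $\mathring uY$ or $u^0Y$. Write $W=\chi_0(\tau(1-s))Y+W_1$, where $\chi_0$ is a fixed cutoff function with $\chi_0(0)=1$, so that $W_1\in H^1_0(B)$. Test the equation with $e^{2c_0\tau(1-s)}\overline{W_1}$. For small $c_0>0$, the terms containing a derivative of the weight are absorbed by \eqref{eq:coercive}. We obtain
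\begin{equation}\label{eq:agmon}
\int_B\big(|\nabla W|^2+\tau^2|W|^2\big)e^{2c_0\tau(1-s)}dx\le C\tau .
\end{equation}
This implies the bound on $B_1$. The same argument outside $B$, with the weight $e^{2c_0\tau\min(s-1,1)}$, gives the analogue of \eqref{eq:agmon} for $u^+Y$ on $1<s<2$.

To prove the asymptotics, it suffices to consider a sequence with $|\kappa|\to\infty$ along which $(\kappa,\ell)/\tau$ converges. Then $\xi/\tau\to\zeta$ with $\re\zeta>0$. Let $\tilde u(y)$ be one of $\mathring u(1-y/\tau)$, $u^0(1-y/\tau)$, $u^+(1+y/\tau)$. By \eqref{eq:agmon},
\begin{equation}\label{eq:scaled}
\int_0^{\tau/2}\big(|\tilde u'|^2+|\tilde u|^2\big)e^{2c_0y}dy\le C .
\end{equation}
The rescaled ordinary differential equation converges, locally uniformly, to $\tilde u''=\zeta^2\tilde u$, and $\tilde u(0)=1$. The only square integrable solution of the limit problem is $e^{-\zeta y}$. So $\tilde u\to e^{-\zeta y}$ in $C^1_{loc}[0,\infty)$. This gives the asymptotics of $a$ and $b$, and the lower bound for $u^+$.

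Finally, Green's formula gives
\[
d=\int_0^1\Big[(\alpha-1)\Big(\mathring u'\,(u^0)'+\frac{\ell(\ell+n-2)}{s^2}\,\mathring u\,u^0\Big)+\kappa^2(\mu-1)\,\mathring u\,u^0\Big]s^{n-1}ds .
\]
With $s=1-y/\tau$, we have $\tau^m(\alpha-1)\to(\frac n2-1)\epsilon y^m$ and $\tau^m(\mu-1)\to\frac n2\epsilon y^m$. The tails are controlled by \eqref{eq:agmon} and \eqref{eq:scaled}. Therefore
\[
d=\epsilon\Big[\big(\tfrac n2-1\big)(\xi^2+\ell^2)+\tfrac n2\kappa^2\Big]\int_0^\infty y^me^{-2\xi y}dy+o(\tau^{1-m}),
\]
which is the stated formula.

\section{A growth estimate near the real axis}\label{app:order}

We prove \eqref{eq:order} by the usual determinant method; compare \cite[Chapter 3]{DZ}. Since $F(k)=F_+(k)-\overline{F_+(\bar k)}$, it suffices to bound the holomorphic function
\[
F_+(k)=\la R_0(k)T(k)^{-1}G,\psi\ra .
\]
Let $t$ be large, $k_0=te^{i\pi/8}$, and $\mathbb D=\{|k-k_0|\le0.9\,t\}\subset\Sc$. Every $k$ with $|k|=t$ and $|\arg k|\le\pi/8$ satisfies $|k-k_0|\le0.8\,t$.

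We work on $\Hc^{-2}$. By \eqref{eq:Tinv}, $\|T(k_0)^{-1}\|\le t^C$. Write
\[
T(k)=T(k_0)(I+K(k)),\qquad K(k)=T(k_0)^{-1}(T(k)-T(k_0)).
\]
We estimate the singular values $s_j(K(k))$ for $k\in\mathbb D$ using \eqref{eq:Tdiff}.

If $\im k\ge0$, the standard bounds for the free resolvent and interior elliptic regularity show that $R_0(k)-R_0(k_0)$ maps $\Hc^{-2}$ to $H^1(B)$ with norm at most $t^C$. If $\im k<0$, the same is true of $R_0^-(k)-R_0(k_0)$, and we must add the operator \eqref{eq:jump}. Replace the exponential in \eqref{eq:jump} by its Taylor polynomial of degree $\lceil Ct\rceil$. This writes the operator as one of rank at most $t^C$ and norm at most $e^{Ct}$, plus one of norm at most $1$, both from $\Hc^{-2}$ to $H^1(B)$.

Now $V(k)$ maps $H^1(B)$ to $\Hc^{-1}$, and the inclusion $\Hc^{-1}\subset\Hc^{-2}$ has singular values $O(j^{-1/n})$. So there is a $J\le t^C$ such that
\[
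\|K(k)\|\le e^{Ct},\qquad s_{J+j}(K(k))\le t^Cj^{-1/n}\qquad\text{for }k\in\mathbb D,\ j\ge1 .
\]
Hence $M(k):=-(-K(k))^{n+1}$ is of trace class, and $\prod_j(1+s_j(M))\le\exp(t^C)$.

Put $\mathcal D(k)=\det(I+M(k))$. Both $|\mathcal D|$ and $\|\mathcal D\,(I+M)^{-1}\|$ are bounded by $\prod_j(1+s_j(M))$; see \cite[Chapters IV and V]{GK}. Since $(I+K)^{-1}=(I+M)^{-1}\sum_{j=0}^n(-K)^j$, we obtain
\[
|\mathcal D|\le\exp(t^C)\quad\text{and}\quad|\mathcal DF_+|\le\exp(t^C)\quad\text{on }\mathbb D,\qquad \mathcal D(k_0)=1 .
\]
By Jensen's inequality, the mean of $\log^-|\mathcal D|$ over $\pa\mathbb D$ is at most $t^C$. So the mean of $\log^+|F_+|$ over $\pa\mathbb D$ is at most $2t^C$. This function is subharmonic, so the Poisson integral gives $\log^+|F_+|\le Ct^C$ for $|k-k_0|\le0.8\,t$. This proves \eqref{eq:order}.

\end{appendices}

\end{document}
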